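\documentclass{article}
\usepackage{amsmath,amsthm,amssymb,geometry,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmpl}[thm]{Example}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\Kb}{\overline{K}}
\newcommand{\Fr}{\mathrm{Fr}}

\title{The Shafarevich Conjecture for Subvarieties of Abelian Varieties over Global Function Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove the Shafarevich conjecture for all smooth subvarieties of an abelian variety without isotrivial part over a global function field, when the characteristic is large in terms of the dimension and degree. No condition is imposed on the codimension, normal bundle or monodromy, and a condition on the characteristic is necessary. The result follows from a Hermite--Minkowski theorem for Gauss maps, which also applies to singular subvarieties. The main new input is a Manin map defined on the fibers of the Gauss map.
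\end{abstract}
\tableofcontents

\section{Introduction}
Let $k$ be a finite field with $q=p^e$ elements, and let $K$ be the function field of a smooth, projective, geometrically connected curve $C$ over $k$. Let $A$ be an abelian variety of dimension $g$ over $K$. We measure degrees with a very ample line bundle $\LL$, and all subvarieties are closed and geometrically integral. Fix a finite set $S$ of places of $K$ outside of which $A$ extends to an abelian scheme $\mathcal{A}$.

A subvariety $X\subset A$ has \textit{good reduction} at $v\notin S$ if its closure in $\mathcal{A}$ is smooth over $\OO_v$. An abelian variety over $\Kb$ is \textit{isotrivial} if it is defined over $\overline{k}$. Our main result is the following.

\begin{thm}\label{main}
For all $g$ and $\delta$ there is a constant $p_0(g,\delta)$ with the following property. Suppose that $p>p_0$, that $\deg A\le\delta$, and that $A_{\Kb}$ has no nonzero isotrivial abelian subvariety. Then, up to translation by $A(K)$, there are only finitely many smooth subvarieties $X\subset A$ of degree at most $\delta$ with good reduction outside of $S$.
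\end{thm}

The constant does not depend on $K$, $A$ or $S$. If $A$ is defined over $k$, the Frobenius twists $X^{(q^\nu)}$ give infinite families, and one can twist the factors of a product independently. Theorem \ref{structure} treats arbitrary $A$, and shows that sums of Frobenius twists are the only source of infinitely many subvarieties.

For the subvarieties that have been studied most over number fields, we obtain a simple explicit bound.

\begin{thm}\label{explicit}
Let $A$ and $\delta$ be arbitrary. Consider the smooth subvarieties $X\subsetneq A$ of degree at most $\delta$, with ample normal bundle and good reduction outside of $S$, such that the inclusion identifies $A$ with the Albanese variety of $X$ and
\[|\chi_{\mathrm{top}}(X)|<p.\]
If $A$ is not isotrivial, they are finite in number up to translation by $A(K)$. If $A$ is defined over $k$, there are finitely many subvarieties $Y\subset A_{\Kb}$ such that each $X_{\Kb}$ is a translate of some $Y^{(q^\nu)}$.
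\end{thm}

Complete intersections of ample hypersurfaces satisfy the geometric hypotheses as soon as $\dim X\ge2$, by the Koszul complex and Mumford's vanishing theorem \cite[\S16]{mumford}. For a hypersurface the bound reads $p>(X^g)$.

We first recall what is known. The Shafarevich conjecture for curves was proved by Parshin and Arakelov over complex function fields \cite{arakelov}, by Szpiro in characteristic $p$ (up to Frobenius) \cite{szpiro}, and by Faltings over number fields \cite{faltings}. Over number fields, Lawrence and Sawin \cite{ls} proved it for hypersurfaces in abelian varieties. Kr\"amer and Maculan \cite{km,km2} treated many subvarieties of large codimension using the monodromy results of \cite{jklm}, and Lu \cite{lu} treated certain complete intersections of small codimension. These works use the method of Lawrence and Venkatesh \cite{lv}, whose monodromy and numerical hypotheses account for their restrictions.

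A proof of Vojta's conjecture has recently been announced \cite{oai}. In view of \cite{cp}, it would settle such finiteness questions over number fields. We do not use it, and neither it nor the Lawrence--Venkatesh method applies in characteristic $p$.

Our approach is through the Gauss map. Put $\omega=H^0(A,\Omega^1_{A/K})$, and let $\PP(\omega)$ be its space of lines. The \textit{conormal variety} $\Lambda_Z\subset A\times\PP(\omega)$ of a subvariety $Z\subsetneq A$ is the closure of the set of pairs $(z,[\xi])$ such that $z$ is a smooth point of $Z$ and $\xi$ vanishes on $T_zZ$. It has dimension $g-1$, and the projection $\gamma_Z:\Lambda_Z\to\PP(\omega)$ is the \textit{Gauss map}.

\begin{defn}
For $v\notin S$, the invariant forms on $\mathcal{A}$ give a model of $\PP(\omega)$ over $\OO_v$. Let $w_v$ be the valuation of $K(\PP(\omega))$ given by its special fiber. We call $\gamma_Z$ \textit{unramified at $v$} if it is dominant and separable, and $w_v$ is unramified in $K(\Lambda_Z)$.
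\end{defn}

We will deduce Theorem \ref{main} from the following statement, in which $Z$ may be singular.

\begin{thm}\label{gauss}
There is a constant $p_1(g,\delta)$ with the following property. Suppose that $p>p_1$, that $\deg A\le\delta$, and that $A_{\Kb}$ has no nonzero isotrivial abelian subvariety. Then, up to translation by $A(K)$, there are only finitely many subvarieties $Z\subset A$ of degree at most $\delta$ whose Gauss map is unramified outside of $S$.
\end{thm}

The proof has three steps. We view the generic point of $\Lambda_Z$ as a point $x$ of $A$ over a finite extension of $K(\PP(\omega))$. First, we attach to $x$ a function $\mu(x)$, which measures the derivative of $x$ along $C$ in the direction normal to $Z$. Its poles are bounded independently of the arithmetic height of $Z$, so there are finitely many possibilities for $\mu(x)$. Second, a trace splits $x$ into a part lying in a finite set and a part killed by $\mu$. Third, the part killed by $\mu$ descends to $K^p$, where we repeat the argument.

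The map $\mu$ is a variant of the Manin map in characteristic $p$, and we take the use of the first jet space and its subgroup of $p$th multiples from Voloch and Buium \cite{voloch,bv}. The idea of studying the Galois module generated by a fiber of the Gauss map is due to Kr\"amer \cite{kramer}. Sums of Frobenius twists also occur in the isotrivial Mordell--Lang theorem of Moosa and Scanlon \cite{ms}.

Our results have two limitations. The abelian variety $A$ is fixed, and we prove no finiteness statement in small characteristic. Example \ref{counter} shows that for every $p$ the conclusion of Theorem \ref{main} fails for some $g$ and $\delta$, but our constants $p_0$ and $p_1$ are surely far from sharp.

Section \ref{s2} sets up heights and reduces Theorem \ref{main} to Theorem \ref{gauss}. Section \ref{s3} constructs $\mu$ and bounds its values, and Section \ref{s4} studies its kernel. We prove Theorem \ref{gauss} in Section \ref{s5} and Theorem \ref{explicit} in Section \ref{s6}.

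We end with some conventions. We assume $g\ge2$, since the theorems are trivial otherwise. We write $F^s$ for a separable closure of a field $F$, and put $K_j=K^{p^j}$. By Chow's theorem \cite{conrad}, homomorphisms and abelian subvarieties of abelian varieties are unchanged by a primary extension of the base field, such as $K/K_j$ or $K/k$. In particular, a model over $K_j$ is unique if it exists. We replace $\LL$ by $\LL\otimes[-1]^*\LL$, which multiplies degrees by at most $2^g$. This bundle is pulled back from the Poincar\'e bundle along the graph of the polarization, so it descends to any such model of an abelian subvariety of $A$.

\section{Gauss Maps and Lagrangian Points}\label{s2}
\subsection{Lagrangian Points and Their Heights}
Choose forms $e_0,\dots,e_n$ spanning $\omega$, with $n\ge1$, and put
\[L=K(\PP^n)=K(\xi_1,\dots,\xi_n),\qquad \xi=e_0+\xi_1e_1+\dots+\xi_ne_n\in\omega\otimes L.\]
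When we discuss Gauss maps, the $e_i$ form a basis and $\PP^n=\PP(\omega)$. We allow spanning sets so that we can restrict the $e_i$ to abelian subvarieties.

\begin{defn}
A point $x\in A(L^s)$ is \textit{Lagrangian} if $x^*\xi=0$ in $\Omega^1_{L^s/K}$. It is \textit{balanced} if the sum of its conjugates over $LK^s$ is torsion.
\end{defn}

Each condition defines a Galois-stable subgroup of $A(L^s)$.

Suppose that $\gamma_Z$ is dominant and separable, of degree $r$. The generic point of $\Lambda_Z$ gives a Lagrangian point $x_Z$ with $L(x_Z)=K(\Lambda_Z)$, whose closure in $A$ is $Z$. The sum $a_Z$ of its $r$ conjugates lies in $A(L)=A(K)$. We put
\[u_Z=rx_Z-a_Z.\]
This point is Lagrangian. As $\Lambda_Z$ is geometrically integral, the trace of $u_Z$ from $K^s(\Lambda_Z)$ to $LK^s$ is zero.

\begin{lemma}\label{translate}
Consider a set of such subvarieties $Z$, with $r$ bounded. Suppose that for each of them there is an integer $m$, in a fixed finite set of positive integers, such that $mu_Z$ lies in a fixed finite set. Then the subvarieties are finite in number up to translation by $A(K)$. The same holds if they are finite in number up to translation by $A(\Kb)$.
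\end{lemma}
\begin{proof}
We have $a_{Z+b}=a_Z+rb$, so $u_Z$ is unchanged by translation, up to conjugacy. It therefore suffices to prove the first claim. Since $A(K)/rA(K)$ is finite, we can translate so that $a_Z$ lies in a finite set. Then $Z$ is a component of the preimage of the closure of $mu_Z$ under the finite map $z\mapsto m(rz-a_Z)$.
\end{proof}

In particular, we are free to replace $K$ by a finite separable extension.

For $x\in A(L^s)$, let $\Lambda_x$ be its closure in $A\times\PP^n$, and define the \textit{height}
\[h(x)=\frac{\Lambda_x\cdot\LL\cdot\OO(1)^{n-1}}{\Lambda_x\cdot\OO(1)^n}.\]
This is a geometric invariant, unrelated to heights over $K$, and it is Galois invariant.

We can compute $h$ on a curve. Let $\ell\subset\PP^n_\Omega$ be the generic line, defined over an algebraically closed field $\Omega\supset K$, and embed $L^s$ in $\Omega(\ell)^s$. Let $F/L$ be finite Galois with group $G$, and put $G^0=\Gal(FK^s/LK^s)$, a normal subgroup of $G$. The compositum $F\cdot\Omega(\ell)$ is the function field of a smooth connected projective curve $\Gamma$. By Bertini's irreducibility theorem, $\Gamma\to\ell$ has Galois group $G^0$. Each $x\in A(F)$ gives a morphism $\Gamma\to A_\Omega$, and
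\[h(x)=\deg(x^*\LL)/|G^0|.\]
By the theorem of the cube, $h$ is a nonnegative quadratic form with rational values.

\begin{lemma}\label{northcott}
For any $H$, the group $A(F)$ has only finitely many balanced points of height at most $H$.
\end{lemma}
\begin{proof}
The group $A(F)$ is finitely generated, by the Lang--N\'eron theorem \cite{conrad}. A point of height zero is constant on $\Gamma$, hence fixed by $G^0$, and so it is torsion if it is balanced. Thus $h$ is a positive definite rational quadratic form on balanced points modulo torsion.
\end{proof}

\begin{lemma}\label{minpoly}
Suppose that $[L(x):L]\le R$ and $h(x)\le H$.
\begin{enumerate}
\item Let $z$ be a quotient of two sections of $\LL$ that is defined at $x$. After clearing denominators, the minimal polynomial of $z(x)$ over $L$ has coefficients in $K[\xi_1,\dots,\xi_n]$ of degree at most $RH$.
\item The normalization of $\mathbb{A}^n_K$ in $L(x)$ is \'etale outside a hypersurface of degree at most $2R^2H$, defined over $K$.
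\end{enumerate}
\end{lemma}
\begin{proof}
Scale the minimal polynomial so that its coefficients are coprime polynomials, of maximal degree $m$. Over $\ell$ it defines a curve in $\ell\times\PP^1$, finite over $\ell$ and of degree $m$ over $\PP^1$. This curve is dominated by the part of $\Lambda_x$ above $\ell$, on which $z$ has degree at most $[L(x):L]\,h(x)$. This proves (1). For (2), choose $z$ so that $z(x)$ generates $L(x)$, which is possible as $K$ is infinite. Then take the product of the discriminant and the leading coefficient.
\end{proof}

\subsection{Reduction to the Statement on Gauss Maps}
\begin{lemma}\label{bounded}
There is an integer $c=c(g,\delta)$ such that, whenever $\deg A\le\delta$ and $\deg Z\le\delta$, the following hold.
\begin{enumerate}
\item If $\gamma_Z$ is dominant and separable, then $r\le c$ and $h(x_Z)\le c$.
\item If $p>c$ and $Z$ has finite stabilizer, then $\gamma_Z$ is dominant and separable.
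\end{enumerate}
\end{lemma}
\begin{proof}
The pairs $(A,Z)$, over all algebraically closed fields, are fibers of a family over a scheme of finite type over $\ZZ$. Stratify the base so that on each stratum the conormal varieties form a flat family and the dimension of the stabilizer is constant. The intersection numbers $r=\Lambda_Z\cdot\OO(1)^{g-1}$ and $\Lambda_Z\cdot\LL\cdot\OO(1)^{g-2}$ then take finitely many values, which gives (1).

In characteristic zero, a subvariety with finite stabilizer has dominant Gauss map \cite{weissauer}. So a stratum with $r=0$ and finite stabilizer lies over finitely many primes. Enlarging $c$ gives $0<r<p$ in the situation of (2).
\end{proof}

\begin{lemma}\label{good}
If $X$ has good reduction at $v$ and $0<\deg\gamma_X<p$, then $\gamma_X$ is unramified at $v$.
\end{lemma}
\begin{proof}
The projectivized conormal bundle of the closure of $X$ is smooth and proper over $\OO_v$, with integral special fiber. It maps to $\PP^{g-1}_{\OO_v}$ with the same degree $r$ on both fibers, since this degree is an intersection number. Its special fiber therefore gives an extension of $w_v$ with ramification index $1$ and residue degree $r$. This is the only extension, and the residue extension is separable because $r<p$.
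\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, assuming Theorem \ref{gauss}]
If $X$ has finite stabilizer, we apply the two lemmas above.

In general, let $B$ be the reduced identity component of the stabilizer of $X_{\Kb}$. This is a Galois-stable abelian subvariety, so it is defined over $K$. Noetherian induction on the family in Lemma \ref{bounded} bounds the following in terms of $g$ and $\delta$: the degree of $B$, the degree of the isogeny to $A/B$ from the complementary abelian subvariety, and the degrees of $A/B$ and $X/B$ for a suitable very ample bundle. By Lemma \ref{translate}, it is harmless to extend $K$ so that this bundle is defined over $K$.

Thus there are finitely many possibilities for $B$, and we fix one. For large $p$ the isogeny above is \'etale, so $A/B$ has no nonzero isotrivial abelian subvariety. Enlarge $S$ so that $A\to A/B$ extends to a smooth map of abelian schemes. The closure of $X$ is then the preimage of the closure of $X/B$, so $X/B$ has good reduction outside of $S$. Its stabilizer is finite, so the first case applies to it. Finally, the image of $A(K)$ in $(A/B)(K)$ has finite index.
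\end{proof}

\section{A Manin Map for Lagrangian Points}\label{s3}
\subsection{Constructing the Map}
Choose a separating element $t\in K$ and put $\partial=d/dt$. Let $\tau A$ be the first jet space of $A$ with respect to $\partial$. Its points in a $K$-algebra $Q$ are the points of $A$ in $Q[\epsilon]/(\epsilon^2)$, where $K$ acts through $a\mapsto a+\epsilon\,\partial a$. It is a commutative algebraic group, and there is an exact sequence
\[0\to\Lie A\to\tau A\to A\to0.\]
A derivation $D$ of a field $F\supset K$ that extends $\partial$ gives a homomorphism $\nabla_D:A(F)\to\tau A(F)$. If $x$ has affine coordinates $y$, then $\nabla_Dx$ has coordinates $(y,Dy)$.

Assume $A\ne0$. Pushing out along $\xi:\Lie A_L\to\Ga$ gives an extension
\[0\to\Ga\to E\to A_L\to0\]
over $L$. For two derivations $D,D'$ of $L^s$ extending $\partial$, the images of $\nabla_Dx$ and $\nabla_{D'}x$ in $E$ differ by $(x^*\xi)(D-D')$. So if $x$ is Lagrangian, we obtain a lift $\tilde x\in E(L(x))$ that \emph{does not depend on $D$}. This freedom in the choice of $D$ is what will control the poles.

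Multiplication by $p$ on $E$ kills $\Ga$, so its image $pE$ is an abelian variety mapping onto $A_L$. Hence $E/pE$ is the quotient of $\Ga$ by a finite subgroup scheme, and is isomorphic to $\Ga$. Fix an isomorphism, and let $\mu:E\to\Ga$ be the quotient map. We write $\mu(x)=\mu(\tilde x)\in L(x)$. This is an additive, Galois-equivariant function of the Lagrangian point $x$. If $A=0$ we put $\mu=0$.

\subsection{Bounding the Poles}
Prime divisors $w$ of $C\times\PP^n$ give valuations of $L$. The vertical ones are the Gauss valuations $w_v$ in the coordinates $\xi_i$. If the $e_i$ form a basis, these agree with the valuations of the introduction for almost all $v$, and we enlarge $S$ so that they agree for $v\notin S$.

\begin{lemma}\label{tame}
Let $F'/L$ have degree less than $p$, and let $w'$ be a valuation of $F'$ above $w$. Let $\pi$ be a uniformizer of $\OO_w$, and let $D$ be a derivation of $\OO_w$. If $w'$ is unramified, or if $D\pi\in\pi\OO_w$, then the extension of $D$ to $F'$ preserves $\OO_{w'}$.
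\end{lemma}
\begin{proof}
The extension is tame. Derivations extend along \'etale maps, so we can pass to strict henselizations. There $\OO_{w'}=\OO_w[\rho]$, with $\rho^m=\pi$ and $p\nmid m$, and we have $D\rho=\rho\,D\pi/(m\pi)$.
\end{proof}

\begin{defn}\label{admissible}
A Lagrangian point is \textit{admissible} if it is defined over an extension $F'/L$ of degree less than $p$ such that
\begin{enumerate}
\item $w_v$ is unramified in $F'$ for all $v\notin S$;
\item for each valuation $w'$ of $F'$ above a prime divisor of $\mathbb{A}^n_K$, the derivation $\partial$ extends to a derivation of $\OO_{w'}$.
\end{enumerate}
\end{defn}

\begin{prop}\label{values}
The map $\mu$ takes only finitely many values on admissible points.
\end{prop}
\begin{proof}
Embed $A$ in projective space. On the $a$th standard affine chart, with coordinates $y$, the composite $\tau A_L\to E\to\Ga$ is given by a polynomial $P_a\in L[y,y']$. So
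\[\mu(x)=P_a\big(y(x),Dy(x)\big)\]
for every Lagrangian $x$ in this chart and every $D$ extending $\partial$.

Extend $\partial$ to $L^s$ by $\partial\xi_i=0$. Let $T$ be the finite set of prime divisors of $C\times\PP^n$ consisting of the hyperplane at infinity, the $w_v$ with $v\in S$, the poles of $\partial$, and the poles of the coefficients of the $P_a$.

Let $x$ be admissible, and let $w'$ be a valuation of $F'$ extending $w$. Choose a chart in which $y(x)$ is integral at $w'$. If $w\notin T$, then some $D$ extending $\partial$ preserves $\OO_{w'}$. This follows from Lemma \ref{tame} if $w$ is vertical, and from condition (2) otherwise. So $\mu(x)$ is integral at $w'$.

If $w\in T$, then $\pi^m\partial$ maps $\OO_w$ into $\pi\OO_w$ for some $m$ depending only on $w$. By Lemma \ref{tame} it preserves $\OO_{w'}$. Taking $D=\partial$, we get $w'(\mu(x))\ge-m_w$ for an integer $m_w\ge 0$ independent of $x$.

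The coefficients of the minimal polynomial of $\mu(x)$ over $L$ therefore lie in
\[H^0\Big(C\times\PP^n,\ \OO\big(p\textstyle\sum_{w\in T}m_w\,w\big)\Big).\]
This is a finite set, and the polynomial has degree less than $p$.
\end{proof}

\begin{lemma}\label{criteria}
Let $[F':L]<p$. Condition (2) of Definition \ref{admissible} holds if the normalization of $\mathbb{A}^n_K$ in $F'$ is smooth over $K$. It also holds if this normalization is \'etale outside a hypersurface of degree less than $p$.
\end{lemma}
\begin{proof}
The first claim holds because derivations extend along smooth maps. For the second, Lemma \ref{tame} handles the unramified divisors. A ramified divisor is defined by an irreducible polynomial $f$ of degree less than $p$. Some $f_i=\partial f/\partial\xi_i$ is then nonzero, and so is prime to $f$. The derivation $\partial-(\partial f/f_i)\,\partial/\partial\xi_i$ preserves $\OO_w$ and kills $f$, so Lemma \ref{tame} applies again.
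\end{proof}

\section{The Kernel of the Manin Map}\label{s4}
The map $\mu$ kills multiples of $p$, so its kernel can only be described after excluding points that are partly divisible by $p$.

\subsection{Primitive Points Descend}
\begin{defn}\label{primitive}
Let $B\subset A$ be an abelian subvariety, with space of invariant forms $\omega_B$. A point $x\in B(L^s)$ is \textit{primitive in $B$} if there is a function field $F'\supset L(x)$ over an algebraically closed field $\Omega\supset K$ such that
\begin{enumerate}
\item $x\in B(F')$ does not lift through any nontrivial \'etale isogeny $B'\to B_\Omega$ of $p$-power degree;
\item $x^*$ is injective on $(\omega_B\otimes\Omega)\otimes_\Omega F'^p$.
\end{enumerate}
\end{defn}

\begin{lemma}\label{nolift}
In this situation, $x$ does not lift through any nontrivial isogeny $B'\to B_{F'}$ whose kernel embeds in $\Ga$.
\end{lemma}
\begin{proof}
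Suppose that it does. Passing to a quotient of $B'$, we may assume that the kernel is either \'etale or $\alpha_p$. In the first case $B'$ is the quotient of $B_{F'}$ by a subgroup scheme of $B[p]$ containing $B[p]^0$. It is then defined over $\Omega$, contrary to (1).

In the second case, the relative Frobenius of $B'$ factors through an isogeny $\psi:B_{F'}\to B'^{(p)}$ of degree $p^{\dim B-1}$. The differential of $\psi$ is nonzero, since otherwise its kernel would have order at least $p^{\dim B}$. Both abelian varieties are defined over $F'^p$, and hence so is $\psi$. The point $\psi(x)$ is the Frobenius image of the lift of $x$, so it is also defined over $F'^p$. Thus $x^*\psi^*\eta=0$ for every invariant form $\eta$ defined over $F'^p$, contrary to (2).
\end{proof}

For a finite Galois extension $F/L$, we put $L_j=K_j(\xi_1,\dots,\xi_n)$ and let $F_j$ be the unique Galois extension of $L_j$ with $F_jL=F$. The Galois groups are the same, and $F_1$ is the kernel of $\partial$ on $F$.

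\begin{prop}\label{kernel}
Let $F/L$ be Galois of degree prime to $p$, and let $B\subset A$ be an abelian subvariety over $K$. Let $x\in B(F)$ be Lagrangian and primitive in $B$, with $\sum_{\gamma\in G^0}\gamma x=0$ and $\mu(x)=0$. Then $B$ has a model $B_1$ over $K_1$. If the forms $e_i|_B$ are defined over $K_1$, then $x\in B_1(F_1)$.
\end{prop}
\begin{proof}
We may assume $B\neq0$. Let $E_B$ and $\mu_B$ be the objects of Section \ref{s3} for $B$, so that $E_B$ is the preimage of $B$ in $E$.

We first show that $\mu_B(x)=0$. Write $\tilde x=py$ with $y\in E(\overline L)$. The image of $y$ in $A$ lies in $B+s$ for some $s\in A[p](\Kb)$. Lift $s$ to $\tau A(\Kb)$, and let $\tilde s\in E(\Kb L)$ be its image. Then $y-\tilde s\in E_B$, so $\mu_B(x)=\mu_B(p\tilde s)\in\Kb L$. Hence $\mu_B(x)$ is fixed by $G^0$. Summing over $G^0$ gives $|G^0|\mu_B(x)=0$, as claimed.

So $x$ lifts through the isogeny $pE_B\to B_L$, whose kernel lies in $\Ga$. By Lemma \ref{nolift} this isogeny is an isomorphism, and so $E_B$ splits. In other words, the class of the torsor $\tau B$ in $H^1(B,\OO_B)\otimes\Lie B$ is killed by the generic form $\xi$. This class is therefore zero. A section of $\tau B$ through the origin is a derivation $D$ of $\OO_B$ that extends $\partial$ and preserves the ideal of the origin. Since $\partial^p=0$, the derivation $D^p$ is a vector field on $B$ vanishing at the origin, so $D^p=0$. By Cartier descent, the kernel of $D$ defines a model $B_1$ over $K_1$.

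Now view $x$ as a $K_1$-morphism from $\operatorname{Spec}F$ to $B_1$, and consider
\[\eta=x^*e_0+\xi_1x^*e_1+\dots+\xi_nx^*e_n\in\Omega^1_{F/K_1}.\]
This space has basis $dt,d\xi_1,\dots,d\xi_n$. The coefficients of the $d\xi_i$ in $\eta$ vanish because $x$ is Lagrangian. The coefficient of $dt$ is the second component of $\tilde x$ in $E_B=pE_B\times\Ga$, so it vanishes too. Thus $\eta=0$. Invariant forms are closed, so
\[0=d\eta=\sum_{i\ge1}d\xi_i\wedge x^*e_i.\]
The coefficient of $d\xi_i\wedge dt$ gives $(x^*e_i)(\partial)=0$ for $i\ge1$, and then $\eta=0$ gives the same for $i=0$. As the $e_i$ span $\omega_B$, the derivation $\partial$ kills the coordinates of $x$.
\end{proof}

\subsection{Points of Small Degree Are Primitive}
A morphism $x:\Gamma\to A_\Omega$ from a smooth connected projective curve \textit{generates} the image of the induced homomorphism $\operatorname{Jac}\Gamma\to A_\Omega$. Fix $\Delta$, and call an abelian subvariety \textit{small} if it is generated by such a morphism with $\deg x^*\LL\le\Delta$. We assume here that all endomorphisms of $A_{\Kb}$, and hence all abelian subvarieties, are defined over $K$.

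\begin{lemma}\label{small}
Suppose that $p>(2g\Delta)^{2g}$.
\begin{enumerate}
\item A sum of small abelian subvarieties with models over $K_j$ has a model over $K_j$.
\item Let $F$ and $\Gamma$ be as in Section \ref{s2}, with $2g(\Gamma)-2<p$. If $x\in B(F)$ generates $B$ and $\deg x^*\LL\le\Delta$, then $x$ is primitive in $B$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $B=\sum B_i$, where $B_i$ is generated by $x_i:\Gamma_i\to A_\Omega$ of degree at most $\Delta$. We may assume that there are at most $g$ terms. Let $\pi:\prod\operatorname{Jac}\Gamma_i\to B$ be the induced surjection, and identify each Jacobian with its dual. The endomorphism $\alpha=\pi\pi^\vee\varphi_\LL$ of $B$ is a composite of two polarizations, so its eigenvalues are real and positive. By \cite[\S21]{mumford} and Poincar\'e's formula, its trace is $2\sum\deg x_i^*\LL\le2g\Delta$. Thus $\alpha$ is an isogeny of degree less than $p$. It follows that
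\begin{equation}\label{section}
\pi s=m\quad\text{for some homomorphism }s\text{ and some integer }m\text{ prime to }p.
\end{equation}

For (1), let $B'$ be the image of $s(B)$ in $\prod B_i$. It is defined over $K$, so it has a model over $K_j$ by Chow's theorem. By \eqref{section}, $B$ is the quotient of $B'$ by a finite subgroup of order prime to $p$. This subgroup is \'etale, so it also descends.

For (2), we take $F'=\Omega(\Gamma)$. By \eqref{section}, the map $\operatorname{Jac}\Gamma\to B$ factors through no isogeny of degree divisible by $p$. This gives condition (1) of Definition \ref{primitive}. It also follows from \eqref{section} that $x^*$ embeds $\omega_B\otimes\Omega$ in $H^0(\Gamma,\Omega^1_\Gamma)$. Choose a basis of the image with distinct orders of vanishing at some point of $\Gamma$. These orders lie between $0$ and $2g(\Gamma)-2$, so they are distinct modulo $p$. The basis therefore stays independent over $F'^p$, which gives condition (2).
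\end{proof}

\section{Proof of Finiteness}\label{s5}
\subsection{The Finite Sets}\label{sets}
Suppose that we are given a chain of abelian subvarieties $A=A^{(0)}\supset A^{(1)}\supset\cdots$, where $A^{(j)}$ has a model $A_j$ over $K_j$. The chain is constant from some index $J$ on.

Assume that $A$ has a full level structure over $K$, of some level at least $3$ and prime to $p$. This can be arranged by extending $K$, and it implies that all endomorphisms are defined over $K$ \cite{silverberg}. The polarization and level structure of $A^{(J)}$ descend to every $K_j$, so its point in the fine moduli space is rational over $\bigcap K_j=k$. Thus $A^{(J)}=B_K$ for an abelian variety $B$ over $k$.

Choose a basis $e_0,\dots,e_{g-1}$ of $\omega$ whose restriction to each $A^{(j)}$ is defined over $K_j$. To do this, start with a $k$-basis of $\omega_B$. Then, for $j=J-1,\dots,0$, lift the basis already chosen to $\omega_{A_j}$ and complete it by forms vanishing on $A^{(j+1)}$.

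Each $K_j$ is a global function field with the same places as $K$. So Sections \ref{s2}--\ref{s4} apply to $A_j$ over $K_j$, with the derivation $d/d(t^{p^j})$. Let $\mu_j$ be the resulting Manin map, and let $M_j$ be the field generated over $L_j$ by its values on admissible points. By Proposition \ref{values}, $M_j/L_j$ is a finite Galois extension. Given $R$ and $H$, put
\begin{align*}
\Sigma_j&=\{\sigma\in A_j(M_j):\ \sigma\text{ balanced},\ h(\sigma)\le H\},\\
\Sigma_\infty&=\{\sigma\in B(k(\xi_1,\dots,\xi_{g-1})^s):\ [L(\sigma):L]\le R,\ h(\sigma)\le H\}.
\end{align*}
These sets are finite, by Lemmas \ref{northcott} and \ref{minpoly}.

Let $\Fr:L_j^s\to L_{j+e}^s$ be an isomorphism that fixes the $\xi_i$ and is the $q$th power map on $K_j$. For $j\ge J$ it carries all the data at level $j$ to those at level $j+e$, if we choose the $\mu_j$ compatibly. Hence
\begin{equation}\label{periodic}
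\Sigma_{j+e}=\Fr(\Sigma_j)\qquad(j\ge J).
\end{equation}
If $\sigma$ has closure $Y$ in $B_K$, then $\Fr(\sigma)$ has closure $Y^{(q)}$.

\subsection{The Decomposition}
With $c$ as in Lemma \ref{bounded}, we put
\[R=c!,\qquad H=R^4c^3,\qquad\Delta=RH,\qquad p_1=\max\big(3R^3H,\ (2g\Delta)^{2g}\big),\]
and we assume $p>p_1$. For $j\ge1$, let $A^{(j)}$ be the sum of all small abelian subvarieties of $A$ that have a model over $K_j$. By Lemma \ref{small}, this is a chain as above.

The next theorem makes no assumption on the isotrivial part of $A$. By \eqref{periodic}, it expresses a fixed multiple of $u_Z$ as a sum of boundedly many Frobenius twists of elements of a finite set.

\begin{thm}\label{structure}
Suppose that $\deg A\le\delta$, that $\deg Z\le\delta$, and that $\gamma_Z$ is unramified outside of $S$. Then
\[R^2u_Z=\sigma_\infty+\sum_{j\ge0}\sigma_j,\]
where $\sigma_\infty\in\Sigma_\infty$, $\sigma_j\in\Sigma_j$, and at most $R$ of the $\sigma_j$ are nonzero.
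\end{thm}
\begin{proof}
Write $u=u_Z$, and let $F$ be the Galois closure of $L(x_Z)$. Its group $G$ has order dividing $R$. The inertia groups of $F_j/L_j$ are those of $F/L$, so $F_j/L_j$ is unramified at $w_v$ for $v\notin S$. By Lemma \ref{minpoly}, the tame cover $\Gamma\to\ell$ has at most $2R^2H+1$ branch points. Hence $2g(\Gamma)-2\le3R^3H<p$.

Every $y\in\ZZ[G]u$ is Lagrangian and satisfies $\sum_{\gamma\in G^0}\gamma y=0$. Thus $|G^0|y=\sum_{\gamma\in G^0}(y-\gamma y)$ lies in the abelian subvariety generated by $y:\Gamma\to A_\Omega$. Consequently,
\begin{equation}\label{inside}
\text{every element of }R\,\ZZ[G]u\text{ lies in the abelian subvariety that it generates.}
\end{equation}

Let $N_j=\Gal(F_j/F_j\cap M_j)$. This is a normal subgroup of $G$, so averaging over it gives a central idempotent $\varepsilon_j\in\QQ[G]$. Put
\[b_j=R^2\prod_{i<j}(1-\varepsilon_i),\qquad x_j=b_ju,\qquad\sigma_j=x_j-x_{j+1}.\]
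A product of the $\varepsilon_i$ is again the average over a normal subgroup, so $b_j\in R\,\ZZ[G]$ and these points are well defined. The $\varepsilon_i$ are orthogonal projections for $h$, and $h(u)=r^2h(x_Z)\le c^3$. Hence $x_j$ and $\sigma_j$ have height at most $H$, and degree at most $\Delta$ on $\Gamma$.

We claim that $x_j\in A_j(F_j)$ for all $j$. This is clear for $j=0$, so suppose that it holds for $j$. Apply Lemma \ref{minpoly} to $x_j$ over $K_j$. Since $2R^2H<p$, Lemma \ref{criteria} shows that $x_j$ is admissible at level $j$, with $F'=L_j(x_j)$. So $\mu_j(x_j)$ lies in $M_j$, and is fixed by $N_j$. The point
\[|N_j|\,x_{j+1}=\sum_{\gamma\in N_j}(x_j-\gamma x_j)\]
therefore lies in $A_j(F_j)$ and is killed by $\mu_j$.

Let $B'$ be the abelian subvariety generated by $x_{j+1}$. It is small, it is contained in $A^{(j)}$, and it contains $x_{j+1}$ by \eqref{inside}. Multiplication by $|N_j|$ is \'etale and $F/F_j$ is purely inseparable, so $x_{j+1}\in A_j(F_j)$ and $\mu_j(x_{j+1})=0$. By Lemma \ref{small}, $x_{j+1}$ is primitive in $B'$.

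Proposition \ref{kernel}, applied over $K_j$, now shows that $B'$ has a model over $K_{j+1}$. Hence $B'\subset A^{(j+1)}$, and the forms $e_i|_{B'}$ are defined over $K_{j+1}$. The second part of the proposition gives $x_{j+1}\in A_{j+1}(F_{j+1})$. This proves the claim.

Since $b_j-b_{j+1}=\varepsilon_jb_j$, the point $\sigma_j\in A_j(F_j)$ is fixed by $N_j$. So it lies in $\Sigma_j$. The ideals $b_j\QQ[G]$ decrease, and so $b_j\ne b_{j+1}$ for at most $|G|\le R$ values of $j$. Let $\sigma_\infty$ be the eventual value of $x_j$. It lies in $B(F_j)$ for all $j$, so the minimal polynomials of its coordinates have coefficients in $\bigcap L_j=k(\xi_1,\dots,\xi_{g-1})$. Thus $\sigma_\infty\in\Sigma_\infty$, and the formula follows from $x_0=R^2u$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gauss}]
Here $B=0$, so $\Sigma_\infty$ and the $\Sigma_j$ with $j\ge J$ consist of the origin. Hence $R^2u_Z$ lies in a finite set, and we conclude by Lemma \ref{translate}.
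\end{proof}

\section{The Bound on the Characteristic}\label{s6}
\subsection{Ample Normal Bundle}
We now prove Theorem \ref{explicit}. We run the same descent, but use the geometry of $X$ in place of Lemmas \ref{minpoly}(2) and \ref{small}.

Let $\mathcal{N}^*$ be the conormal bundle of $X$, so that $\Lambda_X=\PP(\mathcal{N}^*)$ is smooth. By ampleness, $\gamma_X$ is finite and hence flat. Its degree $r$ is the top Chern number of $\Omega^1_X$, so $r=|\chi_{\mathrm{top}}(X)|<p$. By Lemma \ref{good}, $\gamma_X$ is unramified outside of $S$. Write $u=u_X$, and let $F$ be the Galois closure of $L(x_X)$. Its group $G$ has order prime to $p$.

\begin{lemma}\label{uprim}
The point $u$ is primitive in $A$.
\end{lemma}
\begin{proof}
Take $F'=\Kb(\Lambda_X)$. Condition (1) of Definition \ref{primitive} holds because $A$ is the Albanese variety of $\Lambda_X$ and $p\nmid r$.

Suppose that $u^*\eta=0$ for some nonzero $\eta\in\omega\otimes F'^p$. Then $\eta$ is conormal to $X$, so $(x_X,[\eta])$ is an $F'$-point of $\Lambda_X$. As $\gamma_X$ is finite and flat, the extension $\Kb(x_X,[\eta])/\Kb([\eta])$ has degree at most $r$, and so is separable. But $\Kb([\eta])\subset F'^p$, and it follows that $\Kb(X)\subset F'^p$. This is impossible, since $\Lambda_X\to X$ is smooth and $\dim X>0$.
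\end{proof}

\begin{lemma}\label{dichotomy}
Let $N\subset G$ be a normal subgroup, and put $\sigma=\sum_{\gamma\in N}\gamma u$. Then either $r^2\sigma=0$ or $r^2\sigma=r^2|N|u$.
\end{lemma}
\begin{proof}
As $N$ is normal, $\sigma$ is defined over $L(x_X)$. It is therefore a morphism $\Lambda_X\to A$, and so equals $\phi(x_X)$ plus a constant for some $\phi\in\End(A)$. The constant $r\sigma-\phi(u)$ has trace zero, so it is killed by $r$.

Thus $\varepsilon=\phi/(r|N|)\in\End(A)\otimes\ZZ_{(p)}$ acts on $u$ as the average over $N$, modulo torsion. Since $\varepsilon$ commutes with $G$ and $X$ generates $A$, we get $\varepsilon^2=\varepsilon$. It suffices to show that $\varepsilon$ is $0$ or $1$.

If not, $\varepsilon$ gives a decomposition $\omega=\omega_1\oplus\omega_2$ with both summands nonzero. Since $\sigma$ is Lagrangian, $\varepsilon$ preserves $\mathcal{N}^*$. So $\mathcal{N}^*=\mathcal{N}_1\oplus\mathcal{N}_2$, where $\mathcal{N}_i$ is a subbundle of $\omega_i\otimes\OO_X$ of some corank $d_i$, and $d_1+d_2=\dim X$. If $\mathcal{N}_i\ne0$, then the finiteness of $\PP(\mathcal{N}_i)\to\PP(\omega_i)$ forces $d_i=\dim X$. We may assume $\mathcal{N}_1\neq0$, so that $d_2=0$. But then $\mathcal{N}_2\ne0$, which gives $d_2=\dim X>0$, a contradiction.
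\end{proof}

\begin{proof}[Proof of Theorem \ref{explicit}]
Put $A^{(j)}=A$ if $A$ has a model over $K_j$, and $A^{(j)}=0$ otherwise. Form the sets of Section \ref{sets}, with $R=c!$ and $H=R^4c^3$. If $A$ is not isotrivial, then $B=0$. If $A$ is defined over $k$, then $J=0$ and no extension of $K$ is needed.

Suppose that $A^{(j)}=A$ and $u\in A_j(F_j)$, as is true for $j=0$. We check that $u$ is admissible at level $j$. Choose $b\in A(K^s)$ with $rb=a_X$. Then $r(x_X-b)=u$, so $x_X-b\in A_j(L_j^s)$. The closure of this point is a model of $X-b$ over $K_j^s$. Its conormal variety is smooth, and is the base change to $K_j^s$ of the normalization of $\PP^{g-1}_{K_j}$ in $F_j\cap L(x_X)$. So Lemma \ref{criteria} applies to this field, which has degree $r$.

Hence $\mu_j(u)$ is fixed by $N=\Gal(F_j/F_j\cap M_j)$. The point $\sigma$ of Lemma \ref{dichotomy} lies in $\Sigma_j$, and $\mu_j(\sigma)=|N|\mu_j(u)$. If $r^2\sigma=r^2|N|u$, we stop. Otherwise $r^2\sigma=0$, and so $\mu_j(u)=0$. Then Lemma \ref{uprim} and Proposition \ref{kernel} give $A^{(j+1)}=A$ and $u\in A_{j+1}(F_{j+1})$, and we continue. If we never stop, then $u\in\Sigma_\infty$.

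If $A$ is not isotrivial, we stop at some $j<J$, and Lemma \ref{translate} gives the result. If $A$ is defined over $k$, then \eqref{periodic} shows that $m(rX-a_X)=Y_0^{(q^\nu)}$ for some $\nu$, where $m$ and $Y_0$ lie in finite sets. So $X-b=Y^{(q^\nu)}$, where $Y$ is a geometric component of $[mr]^{-1}Y_0$.
\end{proof}

\subsection{Failure in Small Characteristic}
\begin{exmpl}\label{counter}
Let $p$ be any prime, let $q>2$, and take $K=k(t)$ and $S=\{0,\infty\}$. Let $Y$ be the smooth projective curve
\[y^p-y=x+t/x.\]
It has genus $p-1$ and good reduction outside of $S$, and the map $x:Y\to\PP^1$ is \'etale away from $0$ and $\infty$ in every good fiber. At $t=0$, the curve degenerates to two rational curves meeting in $p$ points. So $A=(\operatorname{Jac}Y)^2$ has purely toric reduction there, and has no nonzero isotrivial abelian subvariety. Embed $Y\times Y$ in $A$ using the point above $x=0$.

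Fix $\alpha\in k\setminus\{0,1\}$, and for $\nu\in\ZZ$ let $X_\nu\subset Y\times Y$ be the curve
\[(t^\nu x_1-1)(x_2-1)=\alpha.\]
This is the fiber product of two covers of $\PP^1$, with branch loci $\{1-\alpha,1\}$ and $\{0,\infty\}$. These are disjoint in every fiber, so $X_\nu$ has good reduction outside of $S$. The $X_\nu$ are distinct members of one ample linear system on $Y\times Y$, so they are geometrically connected and all have the same degree.

Only finitely many translations can carry one $X_\nu$ to another. For $p>2$, this is because such a translation preserves $Y\times Y$, which has finite stabilizer. For $p=2$, it is because it preserves an ample line bundle on $A$. Hence the $X_\nu$ form infinitely many classes up to translation.
\end{exmpl}

\begin{thebibliography}{JKLM23}
\bibitem[Ara71]{arakelov} S. Arakelov, \emph{Families of algebraic curves with fixed degeneracies}, Izv. Akad. Nauk SSSR 35 (1971).
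\bibitem[Szp79]{szpiro} L. Szpiro, \emph{Sur le th\'eor\`eme de rigidit\'e de Parsin et Arakelov}, Ast\'erisque 64 (1979).
\bibitem[Fal83]{faltings} G. Faltings, \emph{Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern}, Invent. Math. 73 (1983).
\bibitem[Vol90]{voloch} J. F. Voloch, \emph{Explicit $p$-descent for elliptic curves in characteristic $p$}, Compositio Math. 74 (1990).
\bibitem[Sil92]{silverberg} A. Silverberg, \emph{Fields of definition for homomorphisms of abelian varieties}, J. Pure Appl. Algebra 77 (1992).
\bibitem[BV96]{bv} A. Buium and J. F. Voloch, \emph{Lang's conjecture in characteristic $p$: an explicit bound}, Compositio Math. 103 (1996).
\bibitem[MS04]{ms} R. Moosa and T. Scanlon, \emph{$F$-structures and integral points on semiabelian varieties over finite fields}, Amer. J. Math. 126 (2004).
\bibitem[Con06]{conrad} B. Conrad, \emph{Chow's $K/k$-image and $K/k$-trace, and the Lang--N\'eron theorem}, Enseign. Math. 52 (2006).
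\bibitem[Mum08]{mumford} D. Mumford, \emph{Abelian varieties}, reprint of the second edition, 2008.
\bibitem[Wei11]{weissauer} R. Weissauer, \emph{On subvarieties of abelian varieties with degenerate Gauss mapping}, arXiv:1110.0095.
\bibitem[CP19]{cp} F. Campana and M. P\u{a}un, \emph{Foliations with positive slopes and birational stability of orbifold cotangent bundles}, Publ. Math. IH\'ES 129 (2019).
\bibitem[LV20]{lv} B. Lawrence and A. Venkatesh, \emph{Diophantine problems and $p$-adic period mappings}, Invent. Math. 221 (2020).
\bibitem[Kr\"a22]{kramer} T. Kr\"amer, \emph{Characteristic cycles and the microlocal geometry of the Gauss map, I}, Ann. Sci. \'Ec. Norm. Sup\'er. 55 (2022).
\bibitem[JKLM23]{jklm} A. Javanpeykar, T. Kr\"amer, C. Lehn and M. Maculan, \emph{The monodromy of families of subvarieties on abelian varieties}, arXiv:2210.05166.
\bibitem[KM24]{km} T. Kr\"amer and M. Maculan, \emph{Arithmetic finiteness of very irregular varieties}, arXiv:2310.08485.
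\bibitem[KM25]{km2} T. Kr\"amer and M. Maculan, \emph{The Shafarevich conjecture for varieties with globally generated cotangent}, arXiv:2503.20570.
\bibitem[LS25]{ls} B. Lawrence and W. Sawin, \emph{The Shafarevich conjecture for hypersurfaces in abelian varieties}, Ann. of Math. 202 (2025).
\bibitem[Lu25]{lu} F. Lu, \emph{Special cases of the Shafarevich conjecture for complete intersections in abelian varieties}, arXiv preprint, June 2025.
\bibitem[Ope26]{oai} OpenAI, \emph{Vojta's conjecture and strong Bombieri--Lang}, preprint, December 2026.
\end{thebibliography}
\end{document}
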